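# The Mumford–Shah conjecture for flat cracks minimizing the two-dimensional Griffith energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the crack of a planar Griffith minimizer lies in a thin strip at one scale, then in a smaller ball it consists of at most two $\mathcal C^{1,1/2}$ arcs. Nothing is assumed on the topology of the crack, the elastic energy or the size of the jump. We also classify the minimizers in the whole plane that are flat along a sequence of large scales.

## 1. Introduction

In the variational model of brittle fracture [FM], a displacement $u$ and a crack $K$ in a planar body $\Omega$ have the energy
$$\mathcal G(u,K;\Omega)=\int_{\Omega\setminus K}\mathbf Ae(u):e(u)\,dx+\mathcal H^1(K\cap\Omega),$$
where $\mathbf A\xi=\lambda({\rm tr}\,\xi)I+2\mu\xi$, $\mu>0$ and $\lambda+\mu>0$. The central regularity question, modelled on the Mumford–Shah conjecture, asks whether the crack of a minimizer is a locally finite union of arcs. Babadjian, Iurlano and Lemenant [BIL] proved that an isolated connected component of $K$ is a $\mathcal C^{1,\alpha}$ curve outside a null set. They singled out the accumulation of small components as an obstacle to going further.

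We answer the question wherever the crack is flat. For $x\in K$, let
$$\beta(x,r)=\frac1r\inf_{l}\ \sup_{z\in K\cap B_r(x)}{\rm dist}(z,l),$$
where $l$ runs over the lines through $x$. This flatness is one-sided, so it puts no restriction on the gaps of $K$.

**Theorem 1.1.** *There exist $\varepsilon,\gamma\in(0,1)$, depending only on $\mathbf A$, with the following property. Let $(u,K)$ be a minimizer in $\Omega$, and suppose that $x_0\in K$, $B_r(x_0)\subset\Omega$ and $\beta(x_0,r)\le\varepsilon$. Then, for some $s\in[\gamma r,r]$, the set $K\cap B_s(x_0)$ is one of the following:*

1. *one arc crossing the ball;*
2. *one arc joining the boundary to an interior point, called its tip;*
3. *two disjoint arcs, each joining the boundary to a tip.*

*The arcs are smooth away from the tips and $\mathcal C^{1,1/2}$ up to them.*

The third case is modelled on a *hinge*: two half-planes that rotate relative to each other and are held together by one short ligament. Formulas for the hinges and the opening crack tip are given in Section 2.3.

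**Theorem 1.2.** *Up to isometries, a change of sign and the addition of a rigid motion, the minimizers in $\mathbb R^2$ with $0\in K$ and $\liminf_{R\to\infty}\beta(0,R)=0$ are exactly the opening crack tip and the hinges.*

### Comments about the main result

By Theorem 1.1, a point $x\in K$ is a regular point or the tip of an arc if and only if $\liminf_{r\to0}\beta(x,r)=0$. Components cannot accumulate at such a point. In particular, the conjecture holds for every minimizer whose crack is contained in a $\mathcal C^1$ curve. Rescaled hinges show that the number two is optimal.

There are two closest earlier results.

- Friedrich, Labourie and Stinson [FLS1] proved $\varepsilon$-regularity without topological assumptions, in balls where the crack is flat *and the normalized jump is large*. The singular set has dimension less than one [FLS2]. The condition on the jump excludes tips and hinges.
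- Labourie, Lemenant and Nahon [LLN] proved the conjecture for *connected* cracks and classified the connected global minimizers. They left open whether the crack tip is minimizing.

We use both results. Theorem 1.1 removes the jump condition from the first and, for flat cracks, the connectedness from the second.

For the scalar functional, regularity near a tip is due to Bonnet and David [BD, Da] and to [AM, DFG]. The full scalar conjecture was recently settled [Dea, OAI]. Hinges have no scalar counterpart.

We do not prove the full conjecture for the Griffith energy. Our results say nothing at points where $\beta(x,r)>\varepsilon$ for all small $r$. Triple junctions are such points.

### Comments about the proof

The main tool is a lower bound valid for cracks of any topology. Along a line that misses the crack, the integral of the longitudinal strain is determined by the far field. By Plancherel's formula for the longitudinal X-ray transform (see [Sh]), the elastic energy dominates an average over directions of one-dimensional $H^{1/2}$ energies. By Crofton's formula, the length dominates the same average of the lengths of the projections. The two weights match exactly for opening loads, and the resulting one-dimensional problems can be solved sharply.

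The bound has remainders that detect tilting, overlapping and gaps. They yield Liouville theorems for global minimizers with one or two flat ends, and stopping-time arguments turn these into local regularity.

The blow-up scheme follows the scalar theory [Bo, Da], and the decay lemma is of the usual three-annulus type. Section 6 adapts Weiss's monotonicity formula [We, DS]. The exponential test function in the Appendix is the one familiar from the analytic capacity of linear sets [Po].

### Organization of the paper

Section 2 gives the definitions and the known results that we use. Section 3 deduces the theorems from three propositions. Section 4 contains the lower bound, and Sections 5 and 6 prove the three propositions. The one-dimensional inequality is proved in the Appendix.

## 2. Statement of the problem

### 2.1. Notation and minimizers

We write $z=(x,y)=x+iy$, $z^\perp=(-y,x)$, $B_r=B_r(0)$ and $\mathbb H=\{y>0\}$, and we identify the horizontal axis with $\mathbb R$. With $E=4\mu(\lambda+\mu)/(\lambda+2\mu)$ and $\nu=\lambda/(\lambda+2\mu)$,
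$$E\,\mathbf A^{-1}\sigma=(1+\nu)\sigma-\nu({\rm tr}\,\sigma)I.$$
For $\varphi\in H^{1/2}(\mathbb R)$, we denote by $P\varphi$ its harmonic extension and set $[\varphi]^2=\int_{\mathbb H}|\nabla P\varphi|^2$.

A *pair* in $\Omega$ consists of a relatively closed set $K$ and a map $u\in H^1_{\rm loc}(\Omega\setminus K;\mathbb R^2)$, with locally finite energy. Its stress is $\sigma=\mathbf Ae(u)$.

A pair is a *minimizer* if $K$ is the support of $\mathcal H^1\llcorner K$ and $\mathcal G(u,K;B)\le\mathcal G(v,F;B)$ for every ball $B\Subset\Omega$ and every pair $(v,F)$ that agrees with $(u,K)$ outside $B$. This covers the solutions of the Dirichlet problem in [BIL].

A pair is a *topological minimizer* if the inequality is required only when $F$ separates all points outside $B$ that $K$ separates. A *global minimizer* is a topological minimizer in $\mathbb R^2$. These notions are invariant under $(u,K)\mapsto(r^{-1/2}u(r\,\cdot),K/r)$.

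A point of $K$ is *regular* if $K$ is a $\mathcal C^{1,\alpha}$ arc through it in some neighbourhood, and *singular* otherwise.

### 2.2. Known results

**(K1)** Topological minimizers satisfy $\mathcal G(u,K;B_r(x))\le2\pi r$, and ${\rm div}\,\sigma=0$ in $\mathcal D'(\Omega)$.

**(K2) Compactness** [LL, Theorem 2.7 and Lemma 3.3]. A sequence of topological minimizers has a subsequence converging to a topological minimizer $(u,K)$. The cracks converge locally in Hausdorff distance. On each component of the complement of $K$, the displacements converge in $L^2_{\rm loc}$ after subtraction of rigid motions. Elastic energies converge locally, and length is lower semicontinuous.

**(K3) Connected global minimizers** [LLN]. If the crack of a global minimizer is nonempty and connected, then it is a line or a triple junction with zero stress, or the pair is an opening crack tip.

**(K4) $\varepsilon$-regularity** [FLS1]. Remove from $B_r(x)$ the strip that defines $\beta(x,r)$. Let $q^\pm$ be the rigid motions with the same mean and mean rotation as $u$ on the two remaining parts, and set
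$$J(x,r)=r^{-1/2}\inf_{K\cap B_r(x)}|q^+-q^-|.$$
There are $\varepsilon_0,\gamma_0>0$ such that, for a minimizer, $\beta(x,r)+J(x,r)^{-1}\le\varepsilon_0$ implies that $K\cap B_{\gamma_0r}(x)$ is a $\mathcal C^{1,1/4}$ graph. The proof bounds its rescaled norm in terms of $\mathbf A$ only.

**(K5) Euler equations.** Near a regular point of a topological minimizer, the faces are traction free and the curvature equals, up to sign, the jump of $\mathbf Ae(u):e(u)$. By Schauder theory, the arc is smooth and the stress is smooth up to each face, with bounds depending on the $\mathcal C^{1,\alpha}$ norm of the arc. If $X$ is a smooth compactly supported field and ${\rm supp}\,\nabla X$ contains no singular point, then
$$\int\big(\mathbf Ae(u):e(u)\,{\rm div}X-2\sigma:(\nabla u\nabla X)\big)\,dx+\int_K\tau\cdot\partial_\tau X\,d\mathcal H^1=0,\tag{2.1}$$
where $\tau$ is the unit tangent.

### 2.3. Explicit solutions

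Let $U$ be harmonic in $\mathbb H$, and let $U^*$ satisfy $\nabla U^*=(U_y,-U_x)$. The classical Westergaard solutions are
$$W_1[U]=\tfrac14\big(2U+(1+\nu)yU_y,\ -(1-\nu)U^*-(1+\nu)yU_x\big),$$
$$W_2[U]=\tfrac14\big((1-\nu)U^*-(1+\nu)yU_x,\ 2U-(1+\nu)yU_y\big).$$
We extend $W_i[U]$ to $y<0$ with its $i$-th component odd and the other even. In $\mathbb H$, the stresses $(\sigma_{11},\sigma_{22},\sigma_{12})$ are respectively
$$\tfrac E4(2U_x+yU_{xy},\,-yU_{xy},\,U_y+yU_{yy}),\qquad \tfrac E4(U_y+yU_{yy},\,U_y-yU_{yy},\,-yU_{xy}).\tag{2.2}$$
Thus $W_i[U]$ solves the Lamé system off the axis. On the axis it has jump $Ue_i$ and traction $\frac E4U_ye_i$. The elastic energy of $W_i[P\varphi]$ is $\frac E4[\varphi]^2$.

The *opening crack tip* is
$$u_0=W_2[\,b\,{\rm Im}\,2\sqrt z\,],\qquad K_0=(-\infty,0],\qquad b=2/\sqrt{\pi E}.$$
Its stress $\sigma_0$ vanishes on both faces and is locally Lipschitz away from $0$.

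For $\omega\ne0$, the *hinge* with relative rotation $\omega$ is
$$u_\omega=W_2[\,\omega\,{\rm Re}\sqrt{z^2-a^2}\,],\qquad K_\omega=\mathbb R\setminus(-a,a),\qquad a=\frac8{\pi E\omega^2},$$
where $\sqrt{z^2-a^2}\sim z$ at infinity. For $\pm y>0$ we have $u_\omega=\pm\frac\omega2z^\perp+O(1/|z|)$. The elastic energy of the hinge is $\frac E4\omega^2\frac{\pi a^2}2=a$. Hence
$$\mathcal G(u_\omega,K_\omega;B_R)=2R-a+o(1)\qquad(R\to\infty).\tag{2.3}$$

## 3. The main quantities and proof of the theorems

### 3.1. Convergence near a straight piece of crack

Let minimizers $(u_k,K_k)$ converge to $(u,K)$, and suppose that $K$ is a diameter in some ball centred at $x$. Let $q_k^\pm$ be the rigid motions subtracted on the two sides, and put $q_k=q_k^+-q_k^-$. If the two sides lie in the same component of the complement of $K$, then $q_k=0$.

Along a subsequence, either $q_k$ converges, or $|q_k|\to\infty$ and $q_k/|q_k|$ converges. We call $x$ *degenerate* if the second case holds and the limit vanishes at $x$. A nonzero rigid motion has at most one zero, so a segment contains at most one degenerate point.

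**Lemma 3.1.** *If $x$ is not degenerate, then in a fixed neighbourhood of $x$ the set $K_k$ is a single smooth graph for large $k$. The graphs converge smoothly, and so do the stresses on either side.*

*Proof.* Take $x=0$, subtract $q_k^-$ from $u_k$, and choose $x_k\in K_k$ tending to $0$. For small fixed $\rho$, we have $\beta(x_k,\rho)\to0$.

By Korn's inequality and (K1), the rigid motions in $J(x_k,\rho)$ differ by $O(\sqrt\rho)$ from those computed on two discs of radius $\rho/4$ away from the crack. So if $|q_k|\to\infty$, then $J(x_k,\rho)\to\infty$ for small $\rho$.

If $q_k$ converges, add its limit to $u$ on the upper side, so that $u_k\to u$ on both sides. The limit is smooth up to each face. Writing $u^\pm$ for its traces, we get
$$\liminf_kJ(x_k,\rho)\ge\rho^{-1/2}|u^+(0)-u^-(0)|-C.$$

We claim that $u^+(0)\neq u^-(0)$. Otherwise, we may suppose that both vanish. For $t\ll\rho$, let $S=\{\rho\le|z|\le1.1\rho,\ |y|\le t\}$. In $\overline B_{1.1\rho}$, replace $K_k$ by $\partial S$, replace $u_k$ by $0$ on $B_\rho\cup S$, and cut $u_k$ off radially on the rest of the annulus. The new energy there is at most $0.4\rho+Ct+C\rho^2+o(1)$. The old length is at least $2.2\rho-o(1)$, which contradicts minimality for small $\rho$.

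In both cases (K4) applies for a small $\rho$, and (K5) gives smooth convergence. ∎

### 3.2. Ends

Let $D_1(x,r)$ be the infimum of the numbers $\delta$ for which some half-line $H$ issuing from $x$ satisfies
$${\rm dist}(\cdot,H)\le\delta r\ \text{ on }K\cap B_r(x),\qquad{\rm dist}(\cdot,K)\le\delta r\ \text{ on }H\cap B_r(x).$$
Define $D_2(x,r)$ in the same way with lines through $x$.

Taking the centre as origin, we say that a pair is *$(\eta,N)$-regular at radius $r$* if, in $\{r/2<|z|<2r\}$, the crack consists of $N$ curves $\rho\mapsto\rho e^{i(\pi+\psi_j(\rho))}$ with $\rho|\psi_j'|+\rho^2|\psi_j''|\le\eta$, and moreover:

- for $N=1$, $\sqrt r\,|\sigma\mp\sigma_{\psi_1(r)}|\le\eta$ for one choice of sign, where $\sigma_\phi$ is $\sigma_0$ rotated by the angle $\phi$;
- for $N=2$, $|\psi_1-\psi_2-\pi|\le\eta$ and $\sqrt r\,|\sigma|\le\eta$.

This property passes to limits in the sense of (K2).

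**Lemma 3.2.** *Given $\eta>0$, every small enough $\delta$ has the following property. Let $(u,K)$ be a minimizer in $B_r(x)$ with $D_N(x,r)\le\delta$. If $N=2$, assume also that $x$ is singular. Then $(u,K)$ is $(\eta,N)$-regular about $x$ at radius $\sqrt\delta\,r$.*

*Proof.* Take counterexamples with $\delta_k\to0$ and rescale by $\sqrt{\delta_k}\,r$. By (K2) and (K3), a subsequence converges to the opening tip if $N=1$, and to a line with zero stress if $N=2$.

In the first case the complement is connected, so no point is degenerate. In the second case the origin is degenerate by Lemma 3.1, so no other point is. Lemma 3.1 then gives smooth convergence in the annulus, a contradiction. ∎

The next three propositions are proved in Sections 5 and 6. In the first two, $\eta$ is a small constant depending only on $\mathbf A$.

**Proposition 3.3.** *(i) If a global minimizer is $(\eta,1)$-regular at all large radii, then its crack is a half-line.*

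*(ii) If a topological minimizer is $(\eta,1)$-regular at all radii $r\le r_0$, then $K\cap B_{r_0}$ is a $\mathcal C^{1,1/2}$ arc ending at $0$.*

**Proposition 3.4.** *If a global minimizer is $(\eta,2)$-regular at all large radii, then either its crack is a line or the pair is a hinge.*

**Proposition 3.5.** *Let $(u,K)$ be a global minimizer with $0\in K\subset\mathbb R$. Then, along some sequence $R_k\to\infty$, the sets $K/R_k$ converge to $\mathbb R$ or to a half-line issuing from $0$.*

We fix this $\eta$ and a corresponding small $\delta$ from Lemma 3.2.

### 3.3. Regularity near a half-line

**Proposition 3.6.** *There is $\delta_1>0$ such that, for a minimizer in $B_r(x_0)$, the condition $D_1(x_0,r)\le\delta_1$ implies case 2 of Theorem 1.1 with $s=\sqrt\delta\,r/4$.*

*Proof.* Let $x_0=0$, $r=1$ and $\delta'=\delta/100$. A *chain* is a sequence $x_0,x_1,\dots$ with
$$D_1(x_j,2^{-j})\le\delta',\qquad|x_{j+1}-x_j|\le10\,\delta'2^{-j}.$$
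If a chain ends at $x_n$, then $D_1(x_n,\rho)\le\delta$ for $2^{-n-1}\le\rho\le\frac12$. If a chain is infinite, its limit $x_*$ satisfies the same bound for all $\rho\le\frac12$, and $|x_*|\le\delta/5$. In that case Lemma 3.2 and Proposition 3.3(ii) give the conclusion.

Suppose now that there are minimizers with $D_1(0,1)\to0$ and no infinite chain. Start with $x_j=0$ for as long as possible, and continue until the chain cannot be extended. Its length $n_k$ tends to infinity. Rescale about the last point by $2^{-n_k}$.

By Lemma 3.2, a limit is $(\eta,1)$-regular at all large radii. By Proposition 3.3(i), its crack is a half-line. Since the limit satisfies $D_1(0,1)\le\delta'$, the endpoint $p$ of this half-line has $|p|\le10\delta'$. For large $k$, the point corresponding to $p$ extends the chain, a contradiction. ∎

### 3.4. Regularity near a line

**Proposition 3.7.** *There is $\delta_2>0$ such that, for a minimizer in $B_r(x_0)$, the condition $D_2(x_0,r)\le\delta_2$ implies case 1 or 3 of Theorem 1.1 for some $s\in[\delta_2r,r]$.*

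*Proof.* Take counterexamples with $\delta_2=\delta_k\to0$ and rescale about $x_0$ by $\sqrt{\delta_k}\,r$. A subsequence converges to a line. It suffices to obtain the conclusion in a fixed ball for large $k$.

If $0$ is not degenerate, this is Lemma 3.1. So assume that it is. Then $K_k$ consists of two almost radial smooth arcs in every fixed annulus.

**Step 1. The case without singular points.** If $B_1$ contains no singular point, then $K_k\cap B_1$ consists of one crossing arc and possibly some smooth closed curves. Closed curves cannot occur. Inside such a curve, we could replace $u_k$ by the constant equal to the outer trace at one point of the curve. Erasing a length $\rho$ of crack near that point would then cost only $O(\rho^2)$.

We may therefore assume that there are singular points tending to $0$, and we translate them to $0$. Let $r_k$ be the infimum of the numbers $t$ such that $D_2(0,\rho)\le\delta$ for all $\rho\in[t,2/\sqrt\delta]$. Then $r_k\to0$. By Lemma 3.2, the $k$-th pair is $(\eta,2)$-regular at all radii in $(\sqrt\delta\,r_k,2]$.

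**Step 2. We have $r_k>0$.** Fix $k$ and suppose that $r_k=0$. Let $\omega_\pm(\rho)$ be the mean rotations of $u_k$ on the two sides of the crack in the annulus of radius $\rho$. Korn's inequality gives $|\omega_\pm(\rho)-\omega_\pm(\rho/2)|\le C\rho^{-1/2}$. Hence $\sqrt\rho\,\omega_\pm(\rho)$ stays bounded as $\rho\to0$.

A blow-up at $0$ is $(\eta,2)$-regular at all radii, so its crack is a line by (K3). The origin is singular, so it is degenerate by Lemma 3.1. This forces $\sqrt\rho\,|\omega_+(\rho)-\omega_-(\rho)|\to\infty$ along the blow-up sequence, a contradiction.

**Step 3. Conclusion.** Rescale by $r_k$ and take a limit. It satisfies the hypothesis of Proposition 3.4. Its crack is not a line, by the definition of $r_k$, so the limit is a hinge.

Apply Proposition 3.6 at the two tips of the hinge. Apply Lemma 3.1 at its other crack points, none of which is degenerate. For any large $R$, we find that $K_k\cap B_{Rr_k}$ consists of two disjoint arcs with one tip each. By $(\eta,2)$-regularity these arcs continue to $\partial B_1$, and there is no other crack. ∎

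### 3.5. Proof of Theorem 1.1

We claim that for each $\delta''>0$ there is $\varepsilon>0$ such that
$$\beta(x_0,r)\le\varepsilon\quad\Longrightarrow\quad\min(D_1,D_2)(x_0,\rho r)\le\delta''\ \text{ for some }\rho\in[\sqrt\varepsilon,1].\tag{3.1}$$
Otherwise, take counterexamples with $\varepsilon_k\to0$ and rescale by $\sqrt{\varepsilon_k}\,r$. A limit is a global minimizer whose crack contains $0$ and lies in a line. By Proposition 3.5, it satisfies $\min(D_1,D_2)(0,R)<\delta''/4$ for some large $R$. The approximating pairs then satisfy the conclusion of (3.1), a contradiction.

The theorem follows from (3.1) with $\delta''=\min(\delta_1,\delta_2)$ and Propositions 3.6 and 3.7. ∎

### 3.6. Proof of Theorem 1.2

The tip and the hinges are minimizers by Corollary 4.2 below. Conversely, let $(u,K)$ be as in the theorem. By (3.1), either $D_1(0,R_k)$ or $D_2(0,R_k)$ tends to zero along some sequence $R_k\to\infty$. So $K$ consists of at most two arcs in balls exhausting the plane.

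If there is one arc, then $K$ is connected, and (K3) gives the opening tip or a line. A line is not a minimizer, by the competitors in Step 4 of Section 5.3.

If there are two arcs, then $K$ has exactly two tips. Run the proof of Proposition 3.7 on the rescalings of $(u,K)$, with $\delta_k\to0$ slowly. By Step 3 of that proof, the stopping radii are comparable, in the original variables, to the distance between the tips. They are therefore bounded. Hence $(u,K)$ is $(\eta,2)$-regular about one tip at all large radii, and Proposition 3.4 applies. ∎

## 4. The X-ray lower bound

For $\theta\in(0,\pi)$, set
$$\xi=(\cos\theta,\sin\theta),\qquad l_{\theta,t}=(t,0)+\mathbb R\xi,\qquad\pi_\theta(x,y)=x-y\cot\theta.$$
We average over directions with the probability measure $dm=\frac2\pi\sin^2\theta\,d\theta$. By the Cauchy–Schwarz inequality, every unit vector $\tau$ satisfies
$$c(\tau):=\int|\tau_1-\tau_2\cot\theta|\,dm=\frac2\pi\int_0^\pi\sin\theta\,|\tau_1\sin\theta-\tau_2\cos\theta|\,d\theta\le1,$$
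with equality only for $\tau=\pm e_1$.

For a Borel set $F$ of locally finite length, define
$$\Delta(F)=\int_F(1-c(\tau))\,d\mathcal H^1+\iint\big(\#(F\cap l_{\theta,t})-1\big)_+\,dt\,dm.$$
On the purely unrectifiable part of $F$, if there is one, we put $c=0$. Almost no line meets that part, by Besicovitch's projection theorem. The quantity $\Delta(F)$ is nonnegative and increases with $F$.

Let $K_*$ be $K_0$ or $\mathbb R$, and suppose that $F$ is closed and agrees with $K_*$ outside $B_R$. Put $A_\theta=\pi_\theta(F)$ and $L_\theta=\int(1_{A_\theta}-1_{K_*})\,dt$. The area formula gives
$$\mathcal H^1(F\cap B_R)-\mathcal H^1(K_*\cap B_R)=\int L_\theta\,dm+\Delta(F).\tag{4.1}$$

Lemma A.1 attaches to each $A_\theta$ a number $\Gamma(A_\theta)\ge0$. It vanishes only if $\mathbb R\setminus A_\theta$ is an interval up to a null set.

**Proposition 4.1.** *(i) If a pair $(v,F)$ agrees with $(u_0,K_0)$ outside $B_R$, then*
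$$\mathcal G(v,F;B_R)\ge\mathcal G(u_0,K_0;B_R)+\Delta(F)+\frac1\pi\int\Gamma(A_\theta)\,dm.$$

*(ii) Suppose that, outside $B_R$, $F$ is the axis and $v=\pm\frac\omega2z^\perp$ for $\pm y>0$, with $\omega\neq0$. Then, with $a=8/(\pi E\omega^2)$,*
$$\mathcal G(v,F;B_R)\ge2R-a+\Delta(F)+\int\Big(\frac{2\,\Gamma(A_\theta)}{\pi a}+\frac{(|L_\theta|-2a)^2}{4a}\Big)dm.$$

*Proof.* Let $u_*$ be $u_0$ in case (i) and the piecewise rigid displacement in case (ii). Its jump on the axis is $g\,e_2$, where $g(t)=2b\sqrt{t_-}$ or $g(t)=\omega t$. The field $f=e(v)-e(u_*)$ belongs to $L^2$ and has compact support. Put
$$\varphi_\theta(t)=-\frac1{\sin\theta}\int_{l_{\theta,t}}f\xi\cdot\xi\,d\mathcal H^1.$$
On almost every line missing $F$, the function $v\cdot\xi$ is absolutely continuous and agrees with $u_*\cdot\xi$ far away. The latter jumps by $g(t)\sin\theta$. Therefore
$$\varphi_\theta=-g\quad\text{a.e. outside }A_\theta.\tag{4.2}$$

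**The quadratic term.** Since $\mathbf A^{-1}(\xi\otimes\xi):\xi\otimes\xi=1/E$, every complex symmetric matrix $M$ satisfies $\mathbf AM:\overline M\ge E|M\xi\cdot\xi|^2$. Apply this to $M=\hat f(\rho\xi^\perp)$.

As a function of $\rho$, the quantity $\hat f(\rho\xi^\perp)\xi\cdot\xi$ is the Fourier transform of the line integrals of $f\xi\cdot\xi$. Use Plancherel's formula in polar coordinates and the dilation invariance of $[\,\cdot\,]$. This gives $\varphi_\theta\in H^{1/2}$ for almost every $\theta$, and
$$\int\mathbf Af:f\,dx\ge\frac E{2\pi}\int_0^\pi\sin^2\theta\,[\varphi_\theta]^2\,d\theta=\frac E4\int[\varphi_\theta]^2\,dm.\tag{4.3}$$

In case (ii), $f=e(v)$. By (4.2) and Lemma A.1,
$$[\varphi_\theta]^2\ge\omega^2\big(\pi L_\theta^2/8+\Gamma(A_\theta)\big).$$
Add (4.1), note that $L_\theta\le0$, and complete the square. This proves (ii).

**The linear term.** In case (i), let $p(t)=\frac E4b\,t_+^{-1/2}$ be the normal stress of $u_0$ on the axis. Flamant's formula reads
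$$\sigma_0(z)=\frac2\pi\int_0^\pi p(\pi_\theta z)\,\xi\otimes\xi\,d\theta.$$
Indeed, for $y>0$ the substitution $t=\pi_\theta z$ turns the right side into $(Q+yQ_y,\,Q-yQ_y,\,-yQ_x)$, where $Q$ is the Poisson integral of $p$. This is (2.2), and the case $y<0$ follows by symmetry. Since $p\ge0$ and $\sigma_0\in L^2_{\rm loc}$, Fubini's theorem gives
$$\int\sigma_0:f\,dx=-\iint p\,\varphi_\theta\,dt\,dm.$$

Combine this with (4.3), and use $Eb^2/4=1/\pi$. The difference of the elastic energies is at least
$$\frac1\pi\int\Big([\varphi_\theta/b]^2-2\int_0^\infty\frac{\varphi_\theta/b}{\sqrt t}\,dt\Big)dm\ \ge\ \int\Big(-L_\theta+\frac1\pi\Gamma(A_\theta)\Big)dm,$$
by (4.2) and Lemma A.1. Adding (4.1) proves (i). ∎

**Corollary 4.2.** *The opening crack tip and the hinges are minimizers in $\mathbb R^2$.*

*Proof.* For the tip, this is (i). A compact perturbation of a hinge can be cut off to $\pm\frac\omega2z^\perp$ at radius $R$ at a cost $o(1)$. Compare (ii) with (2.3) and let $R\to\infty$. ∎

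We shall also use the following observation.

**Lemma 4.3.** *Let $K$ be the crack of a global minimizer, and suppose that it contains an unbounded smooth arc. If $\Delta(K)=0$, then $K$ lies in a horizontal line.*

*Proof.* The set $K$ is rectifiable, with horizontal tangent almost everywhere. So the arc contains a horizontal half-line. Suppose that a part of $K$ of positive length lies off the line containing it. For an interval of nearly horizontal directions, a set of lines of positive measure then meets both that part and the half-line. This contradicts $\Delta(K)=0$. Finally, $K$ is the support of its length measure. ∎

## 5. Proof of the rigidity of flat ends

From now on, the constants in asymptotic estimates may depend on the minimizer.

### 5.1. A decay lemma

For an $(\eta,1)$-regular pair, the sign in the definition is constant on any interval of radii, and we take it to be that of $\sigma_0$. With suprema over $\{r/2<|z|<2r\}$, set
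$$d(r)=\sup\rho|\psi'(\rho)|+\sqrt r\,\sup|\sigma-\sigma_{\psi(r)}|\quad(N=1),\qquad d(r)=\sqrt r\,\sup|\sigma|\quad(N=2).$$
Let $w(t)=\max(t^{-3/4},t^{1/4})$.

**Lemma 5.1.** *There are $\eta>0$ and $\Lambda>1$ with the following property. Let $(u,K)$ be a topological minimizer in $B_{2\Lambda r}$ that is $(\eta,N)$-regular at all radii in $[r/\Lambda,\Lambda r]$. If $N=2$, assume that the net force $\int\sigma e_r\,d\mathcal H^1$ vanishes on each of the two arcs of $\partial B_r\setminus K$. Then*
$$d(r)\le\frac12\sup_{r/\Lambda\le\rho\le\Lambda r}\frac{d(\rho)}{w(\rho/r)}.$$

*Proof.* Take counterexamples with $r=1$, $\eta_k\to0$ and $\Lambda_k\to\infty$. Then $d_k:=d_k(1)$ is positive and tends to zero, and $d_k(\rho)\le2w(\rho)d_k$ on $[1/\Lambda_k,\Lambda_k]$.

**Step 1. The linear problem.** Consider a solution of the Lamé system in the slit plane or in a half-plane. Assume that it is traction free away from $0$, has zero net force on circular arcs about $0$, and satisfies
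$$|\sigma|\le C(|z|^{-5/4}+|z|^{-1/4}).\tag{5.1}$$
We use the Kolosov–Muskhelishvili representation [Mu]:
$${\rm tr}\,\sigma=4\,{\rm Re}\,\Phi,\qquad\sigma_{22}-i\sigma_{12}=\Phi(z)+\Theta(\bar z)+(z-\bar z)\overline{\Phi'(z)}.$$
We normalize $\Phi$ to vanish at infinity. By elliptic estimates, both holomorphic potentials then obey the bound in (5.1).

In the slit plane, the boundary conditions say that $\Phi-\Theta$ and $\sqrt z\,(\Phi+\Theta)$ extend holomorphically to $\mathbb C\setminus\{0\}$. Hence $\Phi-\Theta=c/z$ and $\Phi+\Theta=c'/\sqrt z$. In the half-plane, $-\Theta$ continues $\Phi$ to $\mathbb C\setminus\{0\}$, so $\Phi=c/z$.

In both cases the net force is a nonzero multiple of $c$, so $c=0$. The stress therefore vanishes in the half-plane. In the slit plane, it is a combination of the opening and sliding modes, both homogeneous of degree $-1/2$.

**Step 2. The case $N=2$.** After a rotation, the arcs converge to the axis. By Korn's inequality and Schauder estimates, $\sigma_k/d_k$ converges on each side, locally uniformly up to the faces, to a solution as in Step 1. The limit is zero, which contradicts $d_k(1)=d_k$.

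**Step 3. The case $N=1$.** Rotate so that $\psi_k(1)=0$. Summing over dyadic annuli gives
$$|\psi_k|+\rho|\psi_k'|+\sqrt\rho\,|\sigma_k-\sigma_0|\le Cw(\rho)\,d_k.$$
Since $\sigma_0$ vanishes on $K_0$, the stress on the faces of $K_k$ is locally $O(d_k)$. By (K5), the curvature is locally $O(d_k^2)$.

Along a subsequence, $\psi_k/d_k$ therefore converges in $\mathcal C^1_{\rm loc}$ to a function $c_1/\rho+c_2$. The bound by $w$ near $0$ gives $c_1=0$, and $\psi_k(1)=0$ gives $c_2=0$. So $\psi_k=o(d_k)$ in $\mathcal C^1_{\rm loc}$.

Continue $u_0$ analytically across the slit from each side. The difference $u_k-u_0$ solves the Lamé system, with traction $o(d_k)$ in $\mathcal C^1_{\rm loc}$ on the faces. Subtract rigid motions and apply Schauder estimates. Then $(u_k-u_0)/d_k$ converges in $\mathcal C^1_{\rm loc}$, up to the faces, to a traction-free solution $u'$ satisfying (5.1). Its net force vanishes by (K1). By Step 1, $u'$ is a combination of the two modes, up to a rigid motion.

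Now use (2.1) with $X=\chi(|z|)e$, where $e\in\mathbb R^2$ and $\chi=1$ near $0$. Subtract the same identity for $u_0$ and divide by $d_k$. The crack moves by $o(d_k)$, so the derivative of the bulk term of (2.1) at $u_0$ in the direction $u'$ is zero.

For a homogeneous solution with opening and sliding intensities $k_1,k_2$, Irwin's formula for the $J$-integral says that this bulk term is a nonzero multiple of
$$(k_1^2+k_2^2,\,-2k_1k_2)\cdot e.$$
At $u_0$ we have $k_1\ne0=k_2$, so the derivative of this map with respect to $(k_1,k_2)$ is invertible. Thus $u'$ has zero stress. It follows that $d_k(1)=o(d_k)$, a contradiction. ∎

Suppose that the hypotheses of the lemma hold at all radii $r\ge R_0$. For $t>0$, let $h(r)=d(r)/(r^{-3/4}+tr^{1/4})$, which is bounded. Since
$$\rho^{-3/4}+t\rho^{1/4}\le w(\rho/r)\,(r^{-3/4}+tr^{1/4}),$$
the lemma gives $h(r)\le\frac12\sup h$ for $r\ge\Lambda R_0$. So $\sup h$ is bounded independently of $t$. Letting $t\to0$, we get
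$$d(r)\le Cr^{-3/4}\qquad(r\ge R_0).\tag{5.2}$$
If the hypotheses hold at all small radii, the same argument with the weight $tr^{-3/4}+r^{1/4}$ gives
$$d(r)\le Cr^{1/4}.\tag{5.3}$$

### 5.2. Proof of Proposition 3.3

(ii) The crack is an almost radial arc ending at $0$. On its faces, $|\sigma|\le Cd(r)/\sqrt r$. By (K5) and (5.3), its curvature is $O(r^{-1/2})$. Its tangent is therefore $\frac12$-Hölder continuous up to $0$.

(i) By (5.2), $\psi$ has a limit at infinity, which we take to be $0$. Then
$$|\psi|+r|\psi'|+\sqrt r\,|\sigma-\sigma_0|\le Cr^{-3/4}.$$
Let $R$ be large and $\mathcal A_R=\{R<|z|<2R\}$. The map $\Psi(z)=ze^{i\psi(|z|)}$ sends $\mathcal A_R\setminus K_0$ onto $\mathcal A_R\setminus K$. By Korn's inequality, after subtracting a rigid motion from $u$, the function $V=u\circ\Psi-u_0$ satisfies
$$\int_{\mathcal A_R\setminus K_0}\big(|\nabla V|^2+R^{-2}|V|^2\big)\,dx\le CR^{-1/2}.$$
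Any $(\psi,V)$ satisfying these bounds describes a pair in $\mathcal A_R$. By Taylor expansion, its energy is
$$\mathcal G(u_0,K_0;\mathcal A_R)+\mathcal L(\psi,V)+O(R^{-1/2}),$$
where $\mathcal L$ is linear.

Let $\chi$ be a radial cutoff equal to $1$ near $\partial B_R$ and to $0$ near $\partial B_{2R}$. The data $\chi(\psi,V)$ define a pair $(v_R,F_R)$ equal to $(u,K)$ in $B_R$ and to $(u_0,K_0)$ outside $B_{2R}$. The data $(1-\chi)(\psi,V)$ define a pair $(v_R',F_R')$ with the two roles exchanged. The linear terms add up, so in $B_{2R}$
$$\mathcal G(v_R,F_R)+\mathcal G(v'_R,F'_R)=\mathcal G(u,K)+\mathcal G(u_0,K_0)+O(R^{-1/2}).$$

The set $\mathbb R^2\setminus(K\cup B_{2R})$ is connected, so $(v_R',F_R')$ is a topological competitor for $(u,K)$. Hence
$$\mathcal G(v_R,F_R;B_{2R})\le\mathcal G(u_0,K_0;B_{2R})+O(R^{-1/2}).$$
By Proposition 4.1(i), both $\Delta(F_R)$ and $\int\Gamma(\pi_\theta F_R)\,dm$ tend to zero.

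Since $F_R\supset K\cap B_R$, we get $\Delta(K)=0$. By Lemma 4.3, $K$ lies in a horizontal line. For $|\theta-\pi/2|<\pi/4$ and large $R$, we have $\pi_\theta F_R=\pi_\theta K$, because both ends are graphs with small slope. This set is a translate of $K$, and $\Gamma$ vanishes on it for almost every such $\theta$. So $K$ is a half-line up to a null set. Being the support of its length measure, it is a half-line. ∎

### 5.3. Proof of Proposition 3.4

Take $R_0$ large, and let $\Omega_\pm$ be the two components of $\{|z|>R_0\}\setminus K$.

**Step 1. The net forces vanish.** The force $\mathbf f=\int_{\Omega_+\cap\partial B_r}\sigma e_r\,d\mathcal H^1$ does not depend on $r$. Cut along $\partial B_{R_0}$, set the displacement to zero inside, and on $\Omega_+$ add
$$s\,\mathbf f\,\frac{\log_+(R/|z|)}{\log(R/R_0)}.$$
This is a topological competitor, so
$$0\le2\pi R_0-2s|\mathbf f|^2+\frac{Cs^2|\mathbf f|^2}{\log(R/R_0)}.$$
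Letting $R\to\infty$ and then $s\to\infty$ gives $\mathbf f=0$. The same argument applies to $\Omega_-$.

**Step 2. Asymptotics.** By (5.2), $|\sigma|\le Cr^{-5/4}$. The curvature is thus $O(r^{-5/2})$. Each end therefore stays at bounded distance from a half-line, and its tangent converges with error $O(r^{-3/2})$. Korn's inequality and elliptic estimates on dyadic half-annuli give rigid motions $q_\pm$ with
$$|u-q_\pm|+r|\nabla(u-q_\pm)|\le Cr^{-1/4}\quad\text{in }\Omega_\pm.$$

In (2.1), take $X=\chi(|z|/R)e$. The bulk term is $O(R^{-1/4})$, so the limiting directions of the two ends are opposite. We take them horizontal, with $\Omega_+$ above.

Write $q_+-q_-=\mathbf b+\omega z^\perp$. If $\omega\ne0$, move the origin to the zero of this map and subtract $(q_++q_-)/2$ from $u$. Then $q_\pm=\pm\frac\omega2z^\perp$.

**Step 3. Gluing.** Call *rigid pair* the pair whose crack is the axis and whose displacement is $q_\pm$ for $\pm y>0$.

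In the inner half of $\mathcal A_R$, cut $u-q_\pm$ off to zero. In the outer half, where the displacement is now rigid on both sides, move the two arcs to the axis. The resulting energy in $\mathcal A_R$ is $2R+O(R^{-1/2})$. This produces a pair $(v_R,F_R)$ equal to $(u,K)$ in $B_R$ and to the rigid pair outside $B_{2R}$.

Performed in the opposite order, the same operations turn any pair $(v,F)$ equal to the rigid pair outside $B_R$ into a competitor for $(u,K)$ in $B_{2R}$. The length of $K$ in $\mathcal A_R$ is at least $2R$. So, whenever this competitor is topological,
$$\mathcal G(v_R,F_R;B_{2R})\le\mathcal G(u,K;B_R)+2R+o(1)\le\mathcal G(v,F;B_R)+2R+o(1).\tag{5.4}$$

Suppose first that $K$ separates $\Omega_+$ from $\Omega_-$. Use the rigid pair itself as $(v,F)$. Every line $l_{\theta,t}$ meets $F_R$, so $L_\theta=0$ in (4.1). Then (5.4) gives $\Delta(F_R)\to0$. By Lemma 4.3, $K$ lies in a line, and since it separates, it is the whole line.

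**Step 4. The nonseparating case.** Now all competitors in large balls are topological.

If $\omega=0$, cut off the constant jump $\mathbf b$ and erase the axis in $B_{R/2}$. This gives a pair with $\mathcal G(v,F;B_R)\le R+C$. By (5.4), this contradicts $\mathcal H^1(K\cap B_R)\ge2R-C$.

So $\omega\neq0$. Take for $(v,F)$ the hinge $(u_\omega,K_\omega)$, cut off to the rigid pair near $\partial B_R$. By (2.3) and (5.4),
$$\mathcal G(v_R,F_R;B_{2R})\le4R-a+o(1).$$
All the remainders in Proposition 4.1(ii) therefore tend to zero. As in Section 5.2, we deduce that $K$ lies in a horizontal line. Its complement in that line is an interval, of length $2a$.

Finally, place the hinge $u_\omega$ on $K$ and subtract it from $u$. Up to a rigid motion, the difference tends to a constant in each of $\Omega_\pm$, with error $O(r^{-1/4})$. It is traction free, has zero net forces, and has stress $O(r^{-5/4})$. Integration by parts in large balls shows that its elastic energy is zero. Hence $(u,K)$ is a hinge. ∎

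## 6. Proof of Proposition 3.5

We may assume that $K\ne\mathbb R$. The complement of $K$ is then connected, so all competitors are topological.

**Step 1. Representation by harmonic functions.** Write $u=u^{(1)}+u^{(2)}$, where the $i$-th component of $u^{(i)}$ is odd in $y$ and the other is even. By (K1), $\sigma^{(1)}_{22}$ and $\sigma^{(2)}_{12}$ vanish weakly on the axis.

The traces of the two stresses are harmonic in $\mathbb H$. Define harmonic functions $U_1,U_2$ by
$$\partial_xU_1=\tfrac2E{\rm tr}\,\sigma^{(1)},\qquad\partial_yU_2=\tfrac2E{\rm tr}\,\sigma^{(2)},\qquad\nabla U_i(iy)\to0\ \text{ as }y\to\infty.$$
Let $U=(U_1,U_2)$ and $B_R^+=B_R\cap\mathbb H$. By (K1) and the $L^2$ estimate for conjugate functions on half-discs, $\int_{B_R^+}|\nabla U|^2\le CR$.

By (2.2), the stress of $u^{(i)}-W_i[U_i]$ is trace free and divergence free. It is thus given by a holomorphic function in $\mathbb H$ whose real or imaginary part vanishes on the axis. By reflection and the energy bound, this function is zero.

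After adjusting constants, the jump and the traction of $u$ on the axis are therefore
$$U(t,0)+\omega te_2\qquad\text{and}\qquad\tfrac E4\,\partial_yU(t,0),$$
for some $\omega\in\mathbb R$. Poincaré's inequality on dyadic half-discs gives, for $R\ge1$,
$$\int_{\partial B_R^+}|U|^2\,d\mathcal H^1\le CR^2.\tag{6.1}$$

If $\omega\ne0$, then $U_2=-\omega t$ on $\mathbb R\setminus K$. By (6.1), the gaps of $K$ in $(-R,R)$ have length $o(R)$. So $K/R\to\mathbb R$, and we are done. From now on, $\omega=0$.

**Step 2. Minimality of $U$.** Let $\widetilde U-U\in H^1(\mathbb H)$ have bounded support and trace $\varphi$. Let $\widetilde K\subset\mathbb R$ be closed and equal to $K$ outside a bounded set. Suppose that $\widetilde U=0$ on $\mathbb R\setminus\widetilde K$.

Add $W_1[P\varphi_1]+W_2[P\varphi_2]$ to $u$, and cut this term off at a large radius. It decays like $1/|z|$, so the cutoff has vanishing cost. The new pair has crack $\widetilde K$. In the limit, the elastic energy changes by
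$$\frac E4\Big([\varphi]^2+2\int_{\mathbb H}\nabla U:\nabla(\widetilde U-U)\Big)\le\frac E4\int_{\mathbb H}\big(|\nabla\widetilde U|^2-|\nabla U|^2\big).$$
Thus $(U,K)$ minimizes $\int_{\mathbb H}|\nabla U|^2+\frac4E|K|$ under such perturbations.

**Step 3. Monotonicity.** Let $S_r=\mathbb H\cap\partial B_r$ and
$$M(r)=\frac1r\Big(\int_{B_r^+}|\nabla U|^2+\frac4E|K\cap(-r,r)|\Big)-\frac1{2r^2}\int_{S_r}|U|^2.$$
For almost every $r$, compare $(U,K)$ with the $\frac12$-homogeneous extension of $U|_{S_r}$ and the cone over $K\cap\{\pm r\}$. At $r=1$, in polar coordinates, this bounds the bracket by
$$\int_{S_1}\Big(\frac14|U|^2+|\partial_\theta U|^2\Big)+\frac4E\,\#(K\cap\{\pm1\}).$$
Differentiating $M$ and inserting this bound gives
$$M'(r)\ge\frac1r\int_{S_r}\Big|\partial_rU-\frac U{2r}\Big|^2.$$
By (6.1), $M$ is bounded on $[1,\infty)$. Hence, along some sequence $R_k\to\infty$, the functions $R_k^{-1/2}U(R_k\,\cdot)$ converge weakly in $H^1_{\rm loc}(\overline{\mathbb H})$ to a $\frac12$-homogeneous function $U_\infty$.

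**Step 4. Conclusion.** Along a subsequence, the rescaled pairs converge to a global minimizer $(u_\infty,K_\infty)$ with $0\in K_\infty\subset\mathbb R$. Suppose that $K_\infty\ne\mathbb R$. Then the same rigid motions are subtracted in both half-planes. By Korn's inequality the traces converge, so the jump of $u_\infty$ is $U_\infty(\cdot,0)$.

By minimality, $K_\infty$ is the support of this jump. By homogeneity, it is a nonempty cone different from $\mathbb R$, hence a half-line issuing from $0$. ∎

## Appendix. The one-dimensional inequality

We treat two cases together:

- **(a)** $U_*={\rm Im}\,2\sqrt z$ and $K_*=(-\infty,0]$;
- **(b)** $U_*=x$ and $K_*=\mathbb R$.

Let $A\subset\mathbb R$ be closed and equal to $K_*$ outside a bounded set. Put $Z=\mathbb R\setminus A$ and $L=\int(1_A-1_{K_*})\,dt$.

**Lemma A.1.** *There is a number $\Gamma(A)\ge0$ such that every compactly supported $\varphi\in H^{1/2}(\mathbb R)$ with $\varphi=-U_*$ a.e. on $Z$ satisfies*
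$$[\varphi]^2-2\int_{\mathbb R}\varphi\,\partial_yU_*\,dt\ \ge\ \Gamma(A)+\begin{cases}-\pi L&\text{in case (a)},\\ \pi L^2/8&\text{in case (b)}.\end{cases}$$
*If $\Gamma(A)=0$, then $Z$ is an interval up to a null set.*

*Proof.* **Step 1. A test function.** In case (a), choose $T$ with $(-\infty,-T]\subset A\subset(-\infty,T]$, and set
$$h(z)=(z+T)^{-1/2}\exp\Big(\frac12\int_{A\cap[-T,T]}\frac{dt}{z-t}\Big),\qquad V={\rm Im}\int_{2T}^zh.$$
In case (b), set
$$h(z)=\exp\Big(\frac12\int_Z\frac{dt}{z-t}\Big),\qquad V={\rm Re}\int^z\frac{h+h^{-1}}2,$$
with the constant chosen so that $V-x\to0$ at infinity.

The argument of $h$ is $-\pi/2$ times the harmonic measure of $A$ in case (a), and of $Z$ in case (b). So $h^{\pm2}$ takes values in a half-plane. By the Kolmogorov–Smirnov theorem [Du, Theorem 3.2], $h^{\pm1}(\cdot+is)$ converges in $L^p_{\rm loc}(\mathbb R)$ as $s\downarrow0$, for every $p<2$. The limit is nonzero almost everywhere.

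Thus $V$ is continuous up to the axis, and there
$$\text{(a)}\quad V_x=-|h|\,1_A,\quad V_y=|h|\,1_Z;$$
$$\text{(b)}\quad V_x=\frac{h+h^{-1}}2\,1_A\ge1_A,\quad V_y=\frac{|h|-|h|^{-1}}2\,1_Z.$$
In polar coordinates at infinity, $\zeta=V-U_*$ has the expansions
$$\text{(a)}\quad\zeta=Lr^{-1/2}\sin\frac\theta2+O(r^{-3/2});\qquad\text{(b)}\quad\zeta=-\frac{L^2}8\,\frac{\cos\theta}r+O(r^{-2}).$$
These may be differentiated. Green's formula in large half-discs gives
$$\int_{\mathbb R}(U_*V_y-V\partial_yU_*)\,dt=\begin{cases}-\pi L&\text{in case (a)},\\ \pi L^2/8&\text{in case (b)}.\end{cases}\tag{A.1}$$
In case (b), it also gives $\int V_y\,dt=0$.

**Step 2. The inequality.** Integrate $|\nabla P\varphi|^2\ge\nabla(2P\varphi-\zeta)\cdot\nabla\zeta$ over $\{y>s\}$ and let $s\downarrow0$. The limit is justified because $\varphi\in L^q$ for every $q<\infty$. We obtain
$$[\varphi]^2\ge-\int(2\varphi-\zeta)\,\zeta_y\,dt.$$
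On the axis, $\varphi V_y=-U_*V_y$ and $U_*\partial_yU_*=0$. Hence
$$[\varphi]^2-2\int\varphi\,\partial_yU_*\,dt\ge\int VV_y\,dt+\int(U_*V_y-V\partial_yU_*)\,dt.$$
In view of (A.1), the stated inequality holds with $\Gamma(A)=\int VV_y\,dt$.

**Step 3. The sign of $\Gamma$.** In case (a),
$$\Gamma(A)=\iint_{s\in Z,\ t\in A,\ s<t}|h(s)|\,|h(t)|\,ds\,dt.$$
This is nonnegative, and it vanishes only if $Z$ is a half-line up to a null set.

In case (b), integration by parts gives
$$\Gamma(A)=\int_AV_x(s)\Big(\int_s^\infty V_y\,dt\Big)ds.$$
Fix $s\in A$, and let $Z_\pm=Z\cap\{\pm(t-s)>0\}$. Factor $h=h_-h_+$ accordingly. On $Z_+$ we have $h_-\ge1$, strictly if $|Z_-|>0$. Therefore
$$\int_s^\infty V_y\,dt\ \ge\ \frac12\int_{Z_+}\big(|h_+|-|h_+|^{-1}\big)\,dt=0.$$
The last equality is the identity $\int V_y\,dt=0$ applied to the set $Z_+$. The inequality is strict when both $Z_\pm$ have positive measure. Thus $\Gamma(A)\ge0$, with equality only if $Z$ is an interval up to a null set. ∎
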